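\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\X}{\mathbb{X}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\hf}{\tfrac12}

\begin{document}

\title{Large deviations for the number of real zeros of $L'(s,\chi_d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baker and Montgomery conjectured that the number $R_d$ of zeros of $L'(s,\chi_d)$ in $[1/2,1]$ usually has order $\log\log|d|$. For $d=8m\asymp x$, Lamzouri and Nath proved that $R_d\ll\log\log x\,\log\log\log x$ outside a proportion $(\log\log x)^{-1/2+o(1)}$ of the family. We study the size of the exceptional set. With $\mu=1/(\pi\sqrt{2e})$, we show that $R_d\sim\mu\log\log x$ outside a proportion $\exp(-(\log\log x)^{2/3-o(1)})$. For every $0<\alpha<\mu$, the proportion of $d$ with $R_d\le\alpha\log\log x$ has exact order $(\log x)^{-I(\alpha)}(\log\log x)^{-1/2}$, where $I$ is analytic and strictly convex. For every $\alpha>\mu$ we prove the corresponding lower bound for the upper tail, and we find the exact order of that tail on $[1/2+(\log x)^{-\beta},1]$ for each $0<\beta<1$. We also obtain the optimal rate of normal approximation. All results are unconditional.
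\end{abstract}

\maketitle

\section{Introduction}

Since Speiser \cite{Sp} restated the Riemann Hypothesis in terms of $\zeta'(s)$, zeros of derivatives have been used to study $L$-functions themselves. For a quadratic character $\chi_d$ the real zeros of $L'(s,\chi_d)$ are of particular interest. Oscillations of $L'/L$ on $(1/2,1)$ force sign changes of the character sums of $\chi_d$, and real zeros of its Fekete polynomial.

\subsection{The Baker--Montgomery conjecture}
Write $R_d(\sigma_1,\sigma_2)$ for the number of zeros of $L'(s,\chi_d)$ in $[\sigma_1,\sigma_2]$, with multiplicity. Baker and Montgomery \cite{BM} conjectured that $R_d(1/2,1)\asymp\log\log|d|$ for almost all fundamental discriminants. Klurman, Lamzouri and Munsch \cite{KLM} obtained the lower bound $\gg\log\log|d|/\log_4|d|$ for almost all $d$, where $\log_k$ is the $k$-fold logarithm. Lamzouri and Nath \cite{LN} considered the family
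\[
\mc D(x)=\{8m:\ m\text{ odd and squarefree},\ x/2\le m\le x\},
\]
and proved that $R_d(1/2,1)\ll\log\log x\,\log_3x$ with $O(x\log_3x/\sqrt{\log\log x})$ exceptions.

This paper asks how many discriminants are really exceptional. Let $\pr_x$ and $\ex_x$ denote proportion and average over $\mc D(x)$, and put
\[
T=\log\log x,\qquad \mu=\frac1{\pi\sqrt{2e}}.
\]

\begin{thm}\label{T1}
There is an absolute constant $c>0$ such that, uniformly for $2\le V\le\sqrt{\log x}$,
\[
\pr_x\big(|R_d(\hf,1)-\mu T|\ge V\big)\ll\exp(-cV^2/T)+\exp\big(-c(V/\log V)^{2/3}\big).
\]
\end{thm}

In particular, $|R_d(1/2,1)-\mu T|\le\ep T$ outside a proportion $\exp(-c_\ep(T/\log T)^{2/3})$ of the family. This contains the conjecture for $\mc D(x)$, and improves both the bound and the exceptional set in \cite{LN}.

\subsection{The exact size of the exceptional sets}
Our main result has the shape of the classical large deviation estimates for the number of prime factors of an integer.

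\begin{thm}\label{T2}
There is a real-analytic, strictly convex function $I:(0,\infty)\to[0,\infty)$, vanishing only at $\mu$, such that the following hold for fixed $\alpha,\beta$ and large $x$.

\textup{(a)} If $0<\alpha<\mu$, then
\[
\pr_x\big(R_d(\hf,1)\le\alpha T\big)\asymp_\alpha\frac1{(\log x)^{I(\alpha)}\sqrt{\log\log x}}.
\]

\textup{(b)} If $\alpha>\mu$, then
\[
\pr_x\big(R_d(\hf,1)\ge\alpha T\big)\gg_\alpha\frac1{(\log x)^{I(\alpha)}\sqrt{\log\log x}}.
\]

\textup{(c)} If $\alpha>\mu$ and $0<\beta<1$, then
\[
\pr_x\big(R_d(\hf+(\log x)^{-\beta},1)\ge\alpha\beta T\big)\asymp_{\alpha,\beta}\frac1{(\log x)^{\beta I(\alpha)}\sqrt{\log\log x}}.
\]
\end{thm}

The function $I$ is defined in \eqref{defI}. By (b), no bound $R_d(1/2,1)\le C\log\log x$ can hold with an exceptional proportion smaller than every negative power of $\log x$. At the centre of the distribution the same proof gives the following.

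\begin{thm}\label{T3}
With $\sigma_0^2=1/I''(\mu)$ we have
\[
\sup_{u\in\mathbb R}\bigg|\pr_x\bigg(\frac{R_d(\hf,1)-\mu T}{\sigma_0\sqrt T}\le u\bigg)-\frac1{\sqrt{2\pi}}\int_{-\infty}^ue^{-v^2/2}\,dv\bigg|\asymp\frac1{\sqrt{\log\log x}}.
\]
\end{thm}

\begin{rem}
We expect (b) to be sharp, but we do not prove the matching upper bound. On the whole of $[1/2,1]$ our upper bound for this tail is Theorem \ref{T1}, and we do not claim that its exponent $2/3$ is optimal. The difficulty lies next to the central point. Since $I(\alpha)/\alpha\to\infty$, the missing bound for all $\alpha$ would imply that $L(s,\chi_d)$ vanishes to order at least $r=\alpha T$ at $1/2$ with frequency $O(e^{-Ar})$, where $A\to\infty$ with $\alpha$. We know of no unconditional result of that strength.
\end{rem}

We now describe the proof. In the variable $t=-\log(s-1/2)$, the function $-(2s-1)L'/L$ resembles a stationary Gaussian process of mean $1$. The events in Theorem \ref{T2} are far rarer than the error in this approximation. We therefore couple the family with the process in such a way that a failure caused by the large primes stays unlikely \emph{after conditioning on the smaller primes}. This rests on the twisted second moment, and needs no hypothesis on low-lying zeros. On the Gaussian side we find random points at which the zero count splits exactly into independent parts. The resulting renewal equation gives sharp tail estimates, and shows that the two ends of the interval affect them only by bounded factors. Theorem \ref{T1} uses one more observation: many real zeros of $L'$ force $L'/L$ to be small at many almost independent points close to the critical line.

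Several ideas are borrowed. Applying Jensen's formula to $L'/L$ on a geometric sequence of discs, and to $L'$ near $1/2$, comes from \cite{LN}. Gaussian limits and real zeros of random Dirichlet series are studied in \cite{BDIM,AFM}, and exponential concentration for zeros of stationary Gaussian processes in \cite{BDFZ}. The use of stable zeros follows Nazarov and Sodin \cite{NS}, and Section \ref{S4} adapts the renewal and pattern arguments of Kesten \cite{Ke}. Combining majorants on blocks of primes with twisted moments follows Radziwi\l\l\ and Soundararajan \cite{RS} and Arguin, Bourgade and Radziwi\l\l\ \cite{ABR}. Section \ref{S7} uses Selberg's approximation of $L'/L$ \cite{Se}.

\subsection*{Notation}
The positive constants $c,C,\eta$ may change from line to line. We write $\|\cdot\|_r$ for the $L^r$ norm of a random variable. We fix $\gamma=10^{-3}$ and $\kappa=\gamma/20$, and put $n_0=\lfloor T\rfloor$. By \emph{Jensen's bound} we mean the following fact. If $f$ is analytic on a closed disc, then its number of zeros in the concentric disc of half the radius is $\ll\log(M/M')$, where $M$ and $M'$ are the maxima of $|f|$ on the two discs.

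\subsection*{Organization of the paper}
Section \ref{S2} collects mean value estimates. Sections \ref{S3} and \ref{S4} treat the Gaussian process, and Section \ref{S5} constructs the coupling. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S6}, and Theorem \ref{T1} in Section \ref{S7}.

\section{Mean values over the family}\label{S2}

Throughout, $\chi$ is a completely multiplicative function with values in $\{0,\pm1\}$ and $\chi(2)=0$. The random model $\X$ is such a function whose values at odd primes are independent and symmetric, with $\pr(\X(p)=0)=1/(p+1)$. Put $L_y(s,\chi)=\prod_{p\le y}(1-\chi(p)p^{-s})^{-1}$.

A \emph{polynomial of size $M$} is a sum $P(\chi)=\sum a_l\chi(l)$ over odd $l\le M$, with $\sum|a_l|\le M$. Sizes multiply when polynomials are multiplied. The orthogonality relation \cite[Lemma 2.3]{Ho}, in the form \cite[Lemma 2.1]{LN}, gives
\begin{equation}\label{orth}
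\ex_xP(\chi_d)=\ex P(\X)+O(x^{-1/10})\qquad\text{if $P$ has size }x^{1/10}.
\end{equation}
Armon's bound $\ex_x|\sum_{n\le u}\chi_d(n)|^2\ll u\log x$ \cite[Theorem 2]{Ar}, the P\'olya--Vinogradov inequality and partial summation give
\begin{equation}\label{crude}
\ex_x|L(\hf+i\tau,\chi_d)|^2\ll(1+\tau^2)(\log x)^3\qquad(\tau\in\mathbb R).
\end{equation}

We also quote the twisted second moment of Conrey and Soundararajan \cite[Propositions 2.2 and 2.3]{CS}. They write it out for discriminants $-8m$ and note that the method applies in any progression. For $8m$, where the gamma factor changes, see the proof of \cite[Theorem 2.7]{Ho}. Let $\xi_d(s)=(d/\pi)^{s/2-1/4}\Gamma(s/2)L(s,\chi_d)$, and let $W$ be a fixed smooth function with compact support in $(0,\infty)$. For odd $l$, $|z_i|\le2$ and $|\re z_i|\le60/\log x$,
\begin{multline}\label{CS}
\frac1x\sum_{m\text{ odd, squarefree}}W\Big(\frac mx\Big)\chi_{8m}(l)\,\xi_{8m}(\hf+z_1)\xi_{8m}(\hf+z_2)\\
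=\sum_{\pm,\pm}C_x(\pm z_1,\pm z_2)\,\mc M(\pm z_1,\pm z_2;l)+O(l^Cx^{-c}).
\end{multline}
Here $C_x\ll1$ does not depend on $l$, and $\mc M(z_1,z_2;l)$ is the meromorphic continuation of the Euler product $\ex[\X(l)L(\hf+z_1,\X)L(\hf+z_2,\X)]$. It equals $\zeta(1+2z_1)\zeta(1+2z_2)\zeta(1+z_1+z_2)$ times an absolutely convergent product.

\begin{lem}\label{twist}
There is $c_0>0$ with the following property. Let $10\le y\le x$ and $|\tau|\le1$. Let $P$ be a polynomial of size $x^{c_0}$ which involves only primes $p\le y$ and is non-negative for every $\chi$. Then
\[
\ex_x\big[|L(\hf+i\tau,\chi_d)|^2P(\chi_d)\big]\ll\Big(\frac{\log x}{\log y}\Big)^3\max_z\ex\big[|L_y(\hf+z,\X)|^2P(\X)\big]+x^{-c_0},
\]
where the maximum is over $|\re z|\le60/\log x$ and $|z|\le|\tau|+60/\log x$.
\end{lem}

\begin{proof}
Take $W\ge\mathbf 1_{[1/2,1]}$ and sum \eqref{CS} against the coefficients of $P$. Since $\xi_d(\hf+i\tau)$ is real, we need to bound the left side at $z_1=z_2=i\tau$. By the maximum principle it is enough to bound it on the circles $|z_i-i\tau|=r_i/\log x$. We take $(r_1,r_2)=(1,2)$ if $|\tau|\log x\ge10$, and $(30,60)$ otherwise. Then $|z_1|,|z_2|,|z_1\pm z_2|\ge1/\log x$.

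In each main term the primes up to $y$ contribute $\ex[P(\X)L_y(\hf\pm z_1,\X)L_y(\hf\pm z_2,\X)]$, to which we apply the Cauchy--Schwarz inequality. The other primes contribute $O((\log x/\log y)^3)$. Indeed, by the prime number theorem,
\[
\zeta(1+w)\prod_{p\le y}(1-p^{-1-w})\ll1+\frac1{|w|\log y}\qquad(|w|\le4,\ |\re w|\ll1/\log y).\qedhere
\]
\end{proof}

\begin{lem}[Theorem 2.7 of \cite{Ho}]\label{density}
There is $c_1>0$ such that, for $4/\log x<\sigma<1/2$ and $10/\log x<H<x^{c_1}$, the average over $\mc D(x)$ of the number of zeros $\hf+\rho$ of $L(s,\chi_d)$ with $\re\rho>\sigma$ and $|\im\rho|<H$ is $\ll x^{-c_1\sigma}H\log x$.
\end{lem}

\section{Stability of the zeros of a Gaussian process}\label{S3}

Let $B$ be a two-sided Brownian motion, and define
\[
g(v)=2e^v\exp(-e^v),\qquad F(t)=1+\int_{\mathbb R}g(v-t)\,dB(v).
\]
The function $F$ is analytic for $|\im t|<\pi/2$. On $\mathbb R$ it is stationary, with covariance $\cosh^{-2}((t-t')/2)$ and spectral density proportional to $|\Gamma(1+iu)|^2>0$. By Rice's formula its mean number of zeros per unit length is $\pi^{-1}2^{-1/2}e^{-1/2}=\mu$.

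Let $\mc C_j$ and $\mc C_j'$ be the closed discs of centre $j-1/2$ and radii $1$ and $1/2$. Suppose that $f$ is analytic on $\mc C_j$ and real on the real axis. Let $N_j(f)$ be its number of zeros in $(j-1,j]$, and put
\begin{gather*}
h_j(f)=\log^+\Big(1/\sup_{\mc C_j'}|f|\Big),\qquad H_j(f)=1+h_j(f)+\log^+\sup_{\mc C_j}|f|,\\
\Delta_j(f)=\min\Big\{|f(j-1)|,\ |f(j)|,\ \min_{[j-1,j]}\max(|f|,|f'|)\Big\}.
\end{gather*}
Jensen's bound gives $N_j(f)\ll H_j(f)$. For a second such function $\tilde f$ we have
\begin{align}
\sup_{\mc C_j}|f-\tilde f|\le e^{-H_j(f)}&\ \Longrightarrow\ H_j(\tilde f)\le H_j(f)+2,\label{stabH}\\
\sup_{\mc C_j}|f-\tilde f|\le\Delta_j(f)/4&\ \Longrightarrow\ N_j(\tilde f)=N_j(f),\quad\Delta_j(\tilde f)\ge\Delta_j(f)/2.\label{stabN}
\end{align}
For \eqref{stabN}, note that by Cauchy's estimate no function on the segment from $f$ to $\tilde f$ has a multiple zero in $[j-1,j]$ or a zero at an endpoint, when $\Delta_j(f)>0$.

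Let $\omega_j$ be the path $B(j-1+u)-B(j-1)$, $0\le u\le1$. Put $Y_j=\max|\omega_j|$ and $G_j(t)=\int_{j-1}^jg(v-t)\,dB(v)$. The $\omega_j$ are independent, $Y_j$ has Gaussian tails, and integration by parts gives
\begin{equation}\label{decay}
\sup_{\mc C_i}|G_j|\ll Y_je^{-|i-j|}.
\end{equation}

\begin{lem}\label{gauss}
Let $S\subset\mathbb Z$ be finite, let $A,h\ge1$, and let $0<\delta<1$. Then

\textup{(i)} $\pr(H_j(F)\ge h)\ll e^{-ch^2}$;

\textup{(ii)} $\ex\exp(A\sum_{j\in S}H_j(F))\le C_A^{|S|}$, and the same holds with $\sup_{\mc C_j}|F|$ in place of $H_j(F)$;

\textup{(iii)} $\pr(\Delta_j(F)\le\delta\text{ for all }j\in S)\le(C\delta^c)^{|S|}$.
\end{lem}

\begin{proof}
By \eqref{decay}, $\sum_{j\in S}\sup_{\mc C_j}|F-1|\le\sum_ib_iY_i$ with $b_i\ll1$ and $\sum b_i\ll|S|$. This handles the suprema in (i) and (ii), so only $h_j(F)$ needs attention there.

(i) Move the centre of the disc to $0$. Comparing covariances shows that $F$ has the law of
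\[
1+\cosh^{-2}(t/2)\sum_{k\ge0}\xi_k\sqrt{k+1}\,\tanh^k(t/2)
\]
with independent standard Gaussians $\xi_k$. If $h_j(F)\ge h$, then Cauchy's estimate in the variable $\tanh(t/2)$ confines each $\xi_k$ to a fixed interval of length $C^{k+1}e^{-h}$. Use this for $k\le ch$.

(ii) Fix $r$. We claim that the vector $(F^{(k)}(j-\hf))_{0\le k<r,\,j\in S}$ has covariance matrix at least $c_r\mathrm{Id}$. Given coefficients $a_{jk}$, put $A_k(u)=\sum_ja_{jk}e^{iju}$. The corresponding linear form has variance
\[
\gg_r\int_0^{2\pi}\sum_{l=0}^{r-1}\Big|\sum_{k<r}i^k(u+2\pi l)^kA_k(u)\Big|^2du\gg_r\sum a_{jk}^2,
\]
by the invertibility of Vandermonde matrices. This proves the claim. The density of the vector is therefore at most $C_r^{|S|}$, and Cauchy's estimate gives, for any $u_j>0$,
\begin{equation}\label{small}
\pr(h_j(F)\ge u_j\text{ for all }j\in S)\le\prod_{j\in S}C_re^{-ru_j}.
\end{equation}
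Take $r>2A$, sum over subsets of $S$ and positive integers $u_j$, and apply the Cauchy--Schwarz inequality. Note that \eqref{small} used only the covariance bound, and not the mean.

(iii) Suppose that $\Delta_j(f)\le\delta$ and $\sup_{\mc C_j}|f|\ll\delta^{-1/4}$. Then
\begin{equation}\label{grid}
|f|\le\delta\text{ at $j-1$ or $j$},\quad\text{or}\quad|f|,|f'|\ll\delta^{3/4}\text{ at one of $O(1/\delta)$ fixed points}.
\end{equation}
Pass to a subset $S'$ of $S$, of size $\gg|S|$, whose elements are separated by a large constant. Choose one point of $[j-1,j]$ for each $j\in S'$. The values of $(F,F')$ at these points have covariance at least $c\,\mathrm{Id}$, by diagonal dominance. So \eqref{grid} holds for $k$ specified indices of $S'$ with probability at most $(C\delta^{1/2})^k$. By (ii), $\sup_{\mc C_j}|F|>\delta^{-1/4}$ holds for $k$ specified indices with probability at most $(C\delta^{1/4})^k$. One of the two alternatives holds for half of $S'$, and (iii) follows.
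\end{proof}

\begin{lem}\label{stable}
For all $A,\ep>0$ there is $\delta>0$ with the following property. For finite $S\subset\mathbb Z$, outside an event of probability at most $2e^{-A|S|}$, every $S'\subset S$ with $|S'|\le\delta|S|$ satisfies
\[
\sum_{\substack{j\in S\\ j\in S'\text{ or }\Delta_j(F)\le\delta}}H_j(F)\le\ep|S|.
\]
\end{lem}

\begin{proof}
Put $\ell=|S|$ and $A'=(A+2)/\ep$. The probability that some set of at most $2\delta_1\ell$ indices has $\sum H_j(F)>\ep\ell$ is at most $2^\ell C_{A'}^{2\delta_1\ell}e^{-A'\ep\ell}\le e^{-A\ell}$, if $\delta_1$ is small. The probability that more than $\delta_1\ell$ indices have $\Delta_j(F)\le\delta$ is at most $2^\ell(C\delta^c)^{\delta_1\ell}\le e^{-A\ell}$, if $\delta\le\delta_1$ is small.
\end{proof}

\section{A renewal equation for the Gaussian zero count}\label{S4}

Put $N(n)=\sum_{j=1}^nN_j(F)$ and
\[
\varphi(\theta)=\limsup_{n\to\infty}\frac1n\log\ex e^{\theta N(n)}\qquad(\theta\in\mathbb R).
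\]
This is finite by Lemma \ref{gauss}(ii), and it is convex and non-decreasing. The first goal of this section is the following result.

\begin{pro}\label{quasi}
The function $\varphi$ is real-analytic, $\varphi''>0$, $\varphi'(0)=\mu$ and $\varphi'(\mathbb R)=(0,\infty)$. Every real $\theta$ has a complex neighbourhood in which, uniformly,
\[
\ex e^{\zeta N(n)}=U(\zeta)e^{n\varphi(\zeta)}\big(1+O(e^{-\eta n})\big),
\]
with $U$ analytic and non-zero.
\end{pro}

\subsection{Cuts}
Fix a small absolute constant $\ep_0>0$, and put $p_0=\pr(Y_1\le\ep_0)$. For $m\ge0$ let $F_{j,m}=1+\sum_{|i-j|\le m}G_i$. Call the pair $(j,m)$ \emph{admissible} if
\[
Y_j\le\ep_0e^{\kappa m/4}\quad\text{and}\quad\Delta_i(F_{j,m})\ge\hf e^{-\kappa m}\ \text{ whenever }|i-j|\le m/2.
\]
Let $r_j$ be the least such $m$, and put $\mc I_j=[j-r_j,j+r_j]$. The event $r_j=m$ depends only on the $\omega_i$ with $|i-j|\le m$. If $Y_j\le\ep_0$, then $r_j=0$ and $N_j(F_{j,0})=0$.

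Call $(j,m)$ \emph{rough} if $\max_{|i-j|\le m}Y_i>\ep_0e^{\kappa m/4}$, and \emph{degenerate} if it is neither rough nor admissible. For $m\ge1$,
\begin{equation}\label{fail}
\pr((j,m)\text{ is rough})\ll_Ae^{-Am},\qquad\pr((j,m)\text{ is degenerate})\ll me^{-\kappa m/2}.
\end{equation}
The second bound follows from \eqref{grid} with $\delta=e^{-\kappa m}$. It uses only that the $\omega_i$ are independent, and that $G_i(t)$ and $(G_i(t),G_i'(t))$ have bounded densities for $t\in[i-1,i]$. In particular $r_j=o(|j|)$ almost surely.

\begin{lem}\label{local}
Given $i$, let $j$ be the least integer maximizing $r_j-2|i-j|$. Then $|i-j|\le r_j/2$, $N_i(F)=N_i(F_{j,r_j})$, and $\Delta_i(F)\ge\frac14e^{-\kappa r_j}$.
\end{lem}

\begin{proof}
The maximum is at least $r_i\ge0$, which gives the first claim. If $l\notin\mc I_j$, then $|l-i|>r_j/2$, so $r_l\le r_j+2|l-i|\le4|l-i|$. Hence $Y_l\le\ep_0e^{\kappa|l-i|}$. By \eqref{decay}, $\sup_{\mc C_i}|F-F_{j,r_j}|\ll\ep_0e^{-(1-\kappa)r_j/2}$. Now apply \eqref{stabN}.
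\end{proof}

An integer $a$ is a \emph{cut} if no $\mc I_j$ contains both $a$ and $a+1$. Equivalently, each $\mc I_j$ stays on the same side of $a+1/2$ as $j$. This event is the intersection of an event $\mc K_a^-$ depending on $(\omega_j)_{j\le a}$ and an event $\mc K_a^+$ depending on $(\omega_j)_{j>a}$. On it, the other cuts and the counts $N_i(F)$ on each side are determined by the $\omega_j$ on that side, by Lemma \ref{local}. Thus expectations factor at prescribed cuts.

\begin{lem}\label{gap}
Let $\mc N$ be the event that $[1,n-1]$ contains no cut. For each real $\theta$ there is $\eta>0$ such that $\ex[e^{\theta'N(n)};\mc N]\ll e^{(\varphi(\theta)-\eta)n}$ for $|\theta'-\theta|\le\eta$.
\end{lem}

\begin{proof}
By H\"older's inequality it suffices to treat $\theta'=\theta$. Write $N=N(n)$. We choose in turn $A$ large, $\ep$ small, $\delta$ small and $M$ large, and then let $n$ be large.

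Divide $[1,n]$ into $\lfloor n/20M\rfloor$ \emph{cells} of $20M$ consecutive integers, and a remainder. The middle $4M$ integers of a cell form its \emph{core}. Let $\omega_j'$ be new independent paths, each with the law of $\omega_1$ conditioned on $Y_1\le\ep_0$. To \emph{reset} a cell is to replace $\omega_j$ by $\omega_j'$ in its core. A cell is \emph{good} if no $\mc I_j$ with $r_j>M$ meets it and if, after it is reset, $(j,M)$ is admissible for all $j$ within distance $M$ of its core. Let $\mc B$ be the event that at least half of the cells are not good.

\emph{Step 1: the contribution of $\mc B$.} A cell which is not good has a witness. This is a pair $(j,m)$ with $m\ge M$ which is inadmissible, either for $\omega$ or for the sequence with all cells reset, and for which $[j-m-1,j+m+1]$ meets the cell. On $\mc B$, the Vitali covering lemma supplies witnesses with disjoint intervals $[j-m,j+m]$ and $\sum m\ge n/200$. So either the rough ones or the degenerate ones have $\sum m\ge n/400$. Witnesses with disjoint intervals are independent. If each witness of a given kind has probability at most $q(m)$, then for any $b>0$ such a family exists with probability at most
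\begin{equation}\label{union}
\exp\Big(-\frac{bn}{400}+10n\sum_{m\ge M}mq(m)e^{bm}\Big).
\end{equation}
For rough witnesses this is at most $e^{-An}$, by \eqref{fail}.

For degenerate witnesses write $B=\sqrt{1-\delta^2}B^1+\delta B^2$ with independent Brownian motions, and let $F^1,N^1$ correspond to $B^1$. Conditionally on $B^1$, the second bound in \eqref{fail} holds for both sequences, with a constant depending on $\delta$. Taking $b=\kappa/4$ in \eqref{union} gives a conditional probability at most $e^{-\kappa n/2000}$.

The function $F-F^1$ has the law of $O(\delta)$ times $F-1$. Fix $\delta_0>0$. By Lemma \ref{gauss}(ii), if $\delta$ is small then at most $\delta_0n$ indices $j\in[1,n]$ have $\sup_{\mc C_j}|F-F^1|>\delta_0/4$, outside probability $e^{-An}$. Apply Lemma \ref{stable} to $F$ and to $F^1$, and use \eqref{stabN}. For suitable $\delta_0$ this gives $|N-N^1|\le\ep n$ outside probability $O(e^{-An})$. Therefore
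\[
\ex[e^{\theta N};\mc B]\ll e^{|\theta|\ep n-\kappa n/2000}\,\ex e^{\theta N^1}+e^{-An/2}(\ex e^{2\theta N})^{1/2}\ll e^{(\varphi(\theta)-\eta)n}.
\]

\emph{Step 2: creating cuts.} Suppose that $\mc N$ holds, and reset a set $S$ of good cells. If $j$ is farther than $M$ from all reset cores, then $\mc I_j$ avoids them and is unchanged. For all other $j$ we have $r_j\le M$ before and after, and $r_j=0$ afterwards in the reset cores. Hence the new sequence lies in the event $\mc K_S$ that $S$ is exactly the set of cells whose midpoints are cuts.

By Lemma \ref{local}, $N_i(F)$ is unchanged if $i$ is farther than $2M$ from the reset cores. For the other $i$, the interval $\mc I_j$ in that lemma has $r_j\le M$ and lies in the cell, where all $Y_l\le\ep_0e^{\kappa M/4}$. So $N_i(F)\ll H_i(F_{j,r_j})\ll M$, before and after. Thus $N$ changes by $O(M^2|S|)$. The law of the reset sequence has density at most $p_0^{-4M|S|}$ with respect to that of $\omega$. For some $q=q(M,\theta)>0$ we deduce that
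\[
q^{|S|}\,\ex[e^{\theta N};\ \mc N,\text{ all cells of $S$ are good}]\le\ex[e^{\theta N};\mc K_S].
\]
The events $\mc K_S$ are disjoint. Summing over $S$ gives
\[
(1+q)^{\lfloor n/20M\rfloor/2}\,\ex[e^{\theta N};\mc N\setminus\mc B]\le\ex e^{\theta N}.
\]
Together with Step 1 this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quasi}]
Lemma \ref{gap} with $\theta=0$ shows that cuts occur, so $\pr(\mc K_0^\pm)>0$. Splitting at all the cuts in $[0,n]$ gives
\[
\sum_{n\ge0}\ex[e^{\zeta N(n)}]w^n=\frac{U_1(w,\zeta)U_2(w,\zeta)}{1-K(w,\zeta)}+U_3(w,\zeta).
\]
Here $K$ is the generating function of a piece between consecutive cuts, with $w$ marking its length and $e^\zeta$ its zeros. The series $U_1,U_2$ correspond to the first and last pieces, and $U_3$ to the absence of cuts. Since $\pr(\mc K_0^\pm)>0$, the $n$th coefficient of each of these four series is $O(\ex[e^{\re\zeta\,N(n)};\mc N])$. So they are analytic for $|w|<e^{-\varphi(\theta)+\eta}$ and $|\zeta-\theta|<\eta$.

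At $\zeta=\theta$ all coefficients are non-negative, and the left side has radius of convergence $e^{-\varphi(\theta)}$. This forces
\begin{equation}\label{renew}
K(e^{-\varphi(\theta)},\theta)=1.
\end{equation}
The coefficient of $w$ in $K$ is $p_0>0$. Hence this root is simple, and there is no other root with $|w|\le e^{-\varphi(\theta)}$. The implicit function theorem and Cauchy's formula now give the analyticity of $\varphi$ and the asymptotic formula. Differentiating that formula at $0$ gives $\varphi'(0)=\mu$.

Equation \eqref{renew} defines a probability law for the length $\ell$ and the number of zeros $k$ of a piece. Differentiating twice gives $\varphi''=\ex(k-\varphi'\ell)^2/\ex\ell$. The value $(\ell,k)=(1,0)$ has positive mass. So $\varphi''(\theta)=0$ would force $k=0$ almost surely, making $\varphi$ constant, which is false.

From \eqref{renew} we have $\varphi\ge\log p_0$, so $\varphi'(-\infty)=0$. Finally fix an integer $r$. The covariance of $(F(i/r))_{0\le i\le rn}$ lies between $c_r\mathrm{Id}$ and $C_r\mathrm{Id}$, because the periodized spectral density is continuous and positive. Its signs therefore alternate with probability at least $e^{-C_r'n}$. Hence $\varphi(\theta)\ge r\theta-C_r'$ for $\theta>0$, and $\varphi'(+\infty)=\infty$.
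\end{proof}

\subsection{Local estimates}
For $\alpha>0$ define
\begin{equation}\label{defI}
I(\alpha)=\alpha\theta-\varphi(\theta),\qquad\text{where }\varphi'(\theta)=\alpha.
\end{equation}
Then $I'(\alpha)=\theta$ and $I''(\alpha)=1/\varphi''(\theta)$, so $I$ has the properties stated in the introduction.

Fix $\theta$ and the corresponding $\alpha$, and allow constants to depend on $\theta$. Weight $\pr$ by $e^{\theta N(n)}/\ex e^{\theta N(n)}$. By Proposition \ref{quasi} and Hwang's quasi-power theorem \cite{Hw}, the distribution function of $(N(n)-\alpha n)/\sqrt{n\varphi''(\theta)}$ under this measure is within $O(n^{-1/2})$ of the standard normal one. Put $\Theta(k)=n^{-1/2}e^{n\varphi(\theta)-\theta k}$. It follows that, for a suitable constant $C_\theta$ and large $n$,
\begin{equation}\label{llt}
\begin{aligned}
\pr(N(n)=k)&\ll\Theta(k)&&\text{for all }k,\\
\pr(k\le N(n)\le k+C_\theta)&\gg\Theta(k)&&\text{for }|k-\alpha n|\le\sqrt n.
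\end{aligned}
\end{equation}

For an event $\mc B$, possibly on a larger probability space, define
\[
[\mc B]=\sup_k\pr(\mc B,\ N(n)=k)/\Theta(k).
\]
This quantity is subadditive and $O(1)$. Let $\mc F_m$ be the $\sigma$-field generated by the $\omega_j$ with $m<j\le n-m$.

\begin{lem}\label{ends}
\textup{(i)} If $\pr(\mc B\mid\mc F_m)\le\ep$ almost surely, then $[\mc B]\ll e^{Cm}\ep^\eta$.

\textup{(ii)} For $m\le n$, the event that $[0,m]$ or $[n-m,n]$ contains no cut has $[\,\cdot\,]\ll e^{-\eta m}$.
\end{lem}

\begin{proof}
If $m\ge n/4$, then (i) follows from the Cauchy--Schwarz inequality. Otherwise let $a$ and $n-b$ be the first and last cuts in $[m,n-m]$. The event that $a,b$ take given values is the intersection of an inner event, depending on the $\omega_j$ with $a<j\le n-b$, and an independent outer event $\mc O$. Correspondingly $N(n)=N''+N'$. By \eqref{llt} and $\pr(\mc K_0^\pm)>0$, the inner event holds with $N''=k-k'$ with probability
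\[
\ll(1+n-a-b)^{-1/2}e^{(n-a-b)\varphi(\theta)-\theta(k-k')}.
\]
Given the inner paths, $\mc B\cap\mc O\cap\{N'=k'\}$ has probability at most $\ep^u\pr(\mc O,N'=k')^{1-u}$, for any $0<u<1$. With $\theta'=(\theta+u)/(1-u)$ and $u$ small, H\"older's inequality gives
\[
\sum_{k'\ge0}e^{\theta k'}\pr(\mc O,N'=k')^{1-u}\ll\ex[e^{\theta'N'};\mc O]^{1-u}\ll e^{Cm}e^{(\varphi(\theta)-\eta)(a+b)}.
\]
In the last step we used H\"older's inequality again at each end, applying Lemma \ref{gauss}(ii) to the outermost $m$ unit intervals and Lemma \ref{gap} to the stretch without cuts. Summing over $a$ and $b$ gives $O(e^{Cm}\ep^u\Theta(k))$. If $[m,n-m]$ has no cut, the same estimate applies with no inner part and with $n$ in place of $a+b$.

For (ii), run the argument with the first and last cuts in $[0,n]$ and $\ep=1$, and sum only over $\max(a,b)>m$.
\end{proof}

\section{Coupling $-\frac{L'}{L}(s,\chi_d)$ with the Gaussian process}\label{S5}

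For $j\ge1$ let $\mc P_j=\{p:\ j-1<\log\log p\le j\}$. These sets partition the odd primes. Define
\begin{gather*}
F_d(t)=-2e^{-t}\frac{L'}{L}(\hf+e^{-t},\chi_d)=2\frac{d}{dt}\log L(\hf+e^{-t},\chi_d),\\
X_j(t)=\sum_{p\in\mc P_j}\sum_{k\ge1}\frac{\X(p)^k}{kp^{k/2}}\,g(\log\log p^k-t),\qquad\overline G_j(t)=G_j(t)+\frac12\int_{j-1}^jg(v+\log2-t)\,dv.
\end{gather*}
Thus $X_j$ models the contribution of $\mc P_j$ to $F_d$. Since $\int g=2$, we have $F=\sum_{j\in\mathbb Z}\overline G_j$. Put $\lambda_j=e^{\gamma(n_0-j)}$, and let $m_0$ be a large absolute constant.

\begin{pro}\label{couple}
There is a probability space carrying a uniformly distributed $d\in\mc D(x)$, the model $\X$, the motion $B$, and independent $\sigma$-fields $\mc A_j$ $(j\in\mathbb Z)$, with the following properties. The path $\omega_j$ and the $\X(p)$ with $p\in\mc P_j$ are $\mc A_j$-measurable.

\textup{(i)} For $j\ge1$ there is $\mc E_j'\in\mc A_j$, of probability $\ll\exp(-e^{j/3})$, outside which
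\[
\sup_{\mc C_i}|X_j-\overline G_j|\ll\exp(-e^{j/3})e^{-|i-j|}\qquad\text{for all }i.
\]

\textup{(ii)} For $1\le j\le n_0-m_0$ there are events $\mc E_j$ with $\pr(\mc E_j\mid\mc A_i,\ i<j)\ll e^{-\lambda_j}$. Suppose that $m_0\le m\le n_0/4$, that $J=n_0-m$, and that none of $\mc E_1,\dots,\mc E_J$ occurs. Then for $1\le i\le n_0-2m$ we have $L(\hf+e^{-t},\chi_d)\ne0$ on $\mc C_i$, and
\begin{equation}\label{approx}
\sup_{\mc C_i}\Big|F_d-\sum_{j=1}^JX_j\Big|\ll e^{-\gamma m}.
\end{equation}
Moreover, for $i=n_0-2m$,
\begin{equation}\label{centre}
R_d(\hf,\hf+e^{1-i})\ll e^{2m}+H_i(F_d).
\end{equation}
\end{pro}

\begin{proof}[Proof of \textup{(i)}]
We use Skorokhod's embedding. For each $j$ take an independent Brownian motion on $[0,\infty)$, whose restriction to $[0,1]$ is $\omega_j$. Go through the primes of $\mc P_j$ in order. With probability $1/(p+1)$ put $\X(p)=0$. Otherwise run the motion until it has moved by $\pm p^{-1/2}$, and let $\X(p)$ be the sign.

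The time used by $p$ has mean $1/(p+1)$ and variance $O(p^{-2})$. Put $\ep=\exp(-ce^{j/2})$. By the prime number theorem and Kolmogorov's inequality, the time used by the primes with $\log\log p\le j-1+u$ is $u+O(\ep)$ for all $u\in[0,1]$, outside probability $O(\ep)$. By the Brownian modulus of continuity, the corresponding sum of $\X(p)/\sqrt p$ is $\omega_j(u)+O(\ep^{1/3})$, again outside probability $O(\ep)$. By Markov's inequality the sum of $\X(p)^2/p$ is $u+O(\ep)$, with the same exceptional probability. Partial summation now handles the terms $k=1,2$ of $X_j$. The terms $k\ge3$ contribute $O(\ep e^{-|i-j|})$.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
\emph{Step 1: labels.} Fix $j\le n_0-m_0$ and write $\lambda=\lambda_j$. Put
\[
S_j(w;\chi)=-\sum_{p\in\mc P_j}\log\big(1-\chi(p)p^{-1/2-we^{-j}}\big),\qquad Q_j(\chi)=\sum_{k=0}^2\int_{\mathbb R}\frac{|S_j^{(k)}(i\tau;\chi)|^2}{(1+\tau^2)^{3/4}}\,d\tau.
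\]
Each summand of $S_j$ is a linear combination of $\chi(p)$ and $\chi(p)^2$, so these are polynomials in $\chi$. In the model the summands and their first two derivatives are $O(p^{-1/2})$, with mean $O(1/p)$. Hoeffding's and Minkowski's inequalities give
\begin{equation}\label{subg}
\|S_j^{(k)}(w;\X)\|_r\ll\sqrt r\quad(k\le2,\ \re w\ge-60e^j/\log x),\qquad\|Q_j(\X)\|_r\ll r.
\end{equation}
Call $\chi$ \emph{tame at $j$} if $Q_j(\chi)\le\lambda^2$. In that case Sobolev's inequality on the imaginary axis and the Phragm\'en--Lindel\"of principle give
\begin{equation}\label{tame}
|S_j(w)|+|S_j'(w)|\ll\lambda|1+w|^{3/4}e^{-\re w/3}\qquad(\re w\ge0).
\end{equation}

Choose a $\lambda^{-3}$-net of $\{|w|\le\lambda,\ \re w\ge0\}$ which contains $0$ and has $O(\lambda^8)$ points. Let $\mathbf c(\chi)\in\mathbb R^q$, with $q\ll\lambda^8$, list the real and imaginary parts of $\lambda^{21}S_j(w;\chi)$ on the net. Fix an entire function $\Phi$ of exponential type at most $1$ such that $0\le\Phi(u)\ll e^{-\sqrt{|u|}}$ on $\mathbb R$ and $\int\Phi=1$. A multiple of $\prod_k(\sin(b_ku)/(b_ku))^2$ with $b_k=k^{-3/2}/6$ will do. Poisson summation gives $\sum_{a\in\mathbb Z}\Phi(u-a)=1$. Give $\chi$ a random \emph{label} $\ba\in\mathbb Z^q$, with probabilities
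\[
\psi_{\ba}(\chi)=\prod_{k\le q}\Phi(c_k(\chi)-a_k).
\]
Given $\chi$, the labels for different $j$ are independent.

Say that $\chi$ \emph{matches} $\ba$ if $\max_k|c_k(\chi)-a_k|\le\lambda^{20}$. For every $\chi$ this fails with probability $O(e^{-\lambda^{10}/3})$. If $\chi$ and $\chi'$ are tame at $j$ and match the same label, then \eqref{tame} gives
\begin{equation}\label{close}
S_j(w;\chi)-S_j(w;\chi')\ll1/\lambda\qquad(|\arg w|\le6/5).
\end{equation}
Here we use the net when $|w|\le\lambda$, and the exponential decay otherwise.

Put $\pi_j(\ba)=\ex\psi_{\ba}(\X)$. Call $\ba$ \emph{typical} if $\pi_j(\ba)\ge e^{-\lambda^9}$ and $\max|a_k|\le\lambda^{23}$. A label matched by a tame $\chi$ satisfies the second condition, and only $\exp(O(\lambda^8\log\lambda))$ labels do so. Hence the label of $\X$ is typical outside probability $O(e^{-c\lambda^2})$.

\emph{Step 2: the labels of $\chi_d$.} Let $r$ be the least even integer exceeding $\lambda^{60}$. The function $u\mapsto\prod_k\Phi(uc_k-a_k)$ is bounded by $1$ on $\mathbb R$, and has exponential type at most $\sum|c_k|$. By Bernstein's inequality, its value at $u=1$ differs from its Taylor polynomial of degree $r-1$ by at most $(q\sum c_k^2)^{r/2}/r!$. Adding and subtracting this quantity gives polynomials $\psi_{\ba}^\pm$ in $\chi$. By \eqref{subg},
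\begin{equation}\label{major}
\psi_{\ba}^-\le\psi_{\ba}\le\psi_{\ba}^+,\qquad\|\psi_{\ba}^+(\X)-\psi_{\ba}^-(\X)\|_2\le(C\lambda^{29}/\sqrt r)^r\le e^{-r}.
\end{equation}
These polynomials have size $\exp(O(\lambda_j^{61}e^j))$, and so does $Q_j^{\lceil\lambda_j\rceil}$. A product with one such factor for each $j\le n_0-m_0$ therefore has size $x^{\min(c_0,1/10)}$, if $m_0$ is large.

Let $\ba_1,\dots,\ba_J$ be typical labels, and abbreviate $\psi_j=\psi_{\ba_j}$. We have
\[
\prod_j\psi_j^+-\sum_j(\psi_j^+-\psi_j^-)\prod_{i\ne j}\psi_i^+\le\prod_j\psi_j\le\prod_j\psi_j^+,\qquad\prod_j\pi_j(\ba_j)\ge\exp(-C(\log x)^{9\gamma}).
\]
By \eqref{orth}, \eqref{major} and independence in the model, the probability that $\chi_d$ receives these labels is
\begin{equation}\label{labels}
\big(1+O(e^{-\lambda_J^2})\big)\prod_{j\le J}\pi_j(\ba_j).
\end{equation}
Condition on typical labels $\ba_1,\dots,\ba_{j-1}$ for $\chi_d$. By \eqref{labels}, the law of the next label is within $O(e^{-\lambda_j})$ of $\pi_j$ in total variation. Also $\chi_d$ fails to be tame at $j$ with conditional probability $O(e^{-\lambda_j})$. This follows on applying \eqref{orth} and \eqref{subg} to $(Q_j/\lambda_j^2)^{\lceil\lambda_j\rceil}\prod_{i<j}\psi_i^+$.

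\emph{Step 3: the coupling.} Generate pairs $(\ba_j,\ba_j')$ for $j=1,\dots,n_0-m_0$ in turn. Given the past, $\ba_j$ has the law of the $j$th label of $\chi_d$ conditioned on $\ba_1,\dots,\ba_{j-1}$, while $\ba_j'$ has law $\pi_j$. We couple the two maximally. Then choose $d$ from its conditional law given all the $\ba_j$. Independently, choose the $j$th set of data in the proof of (i) from its conditional law given that the label of $\X$ is $\ba_j'$. Let $\mc A_j$ be generated by these data and $\ba_j'$. For the remaining $j$, choose the data independently.

All marginals are then correct. Moreover, given $\ba_i$ and $\mc A_i$ for $i\le j$, the law of $d$ and its labels is their conditional law given $\ba_1,\dots,\ba_j$ alone. Let $\mc G_j$ be the event that, for every $i\le j$, the label $\ba_i=\ba_i'$ is typical and both $\chi_d$ and $\X$ match it and are tame at $i$. Steps 1 and 2 show that
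\begin{equation}\label{G}
\pr(\mc G_{j-1}\setminus\mc G_j\mid\mc A_i,\ i<j)\ll e^{-\lambda_j}.
\end{equation}

\emph{Step 4: comparison with an Euler product.} Let $J=n_0-m\ge3n_0/4$, and now write $\lambda=\lambda_J$, $y=\exp(e^J)$ and $w=ze^J$. Fix typical labels $\ba_1,\dots,\ba_J$. Let $s_j$ be $\lambda_j^{-21}$ times the coordinate of $\ba_j$ belonging to $\re S_j(0)$. Thus $|s_j|\le\lambda_j^2$. Put $\Sigma=\sum_{j\le J}s_j$. Let $\mc T$ be the set of $d$ for which $\chi_d$ is tame and matches $\ba_j$ at every $j\le J$. By \eqref{tame}, for $d\in\mc T$ and $\re z\ge0$,
\begin{equation}\label{Ly}
\log L_y(\hf+z,\chi_d)-\Sigma\ll\sum_{j\le J}\big(\lambda_j^{-1}+\lambda_j|ze^j|^{3/4}\big)\ll\lambda|1+w|^{3/4}.
\end{equation}
For $|\re z|\le60/\log x$ we claim that
\begin{equation}\label{block}
\ex\big[\psi_j^+(\X)\,|e^{S_j(ze^j;\X)}|^2\big]\le\pi_j(\ba_j)\exp\big(2s_j+C/\lambda_j+2\lambda_j^5|ze^j|^{3/4}\big).
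\end{equation}
Such a bound is clear for the contribution of $\psi_j$ on the event that $\X$ matches $\ba_j$ and $|S_j(ze^j)-S_j(0)|\le\lambda_j^5\min(1,|ze^j|)$. The rest is $O(e^{-c\lambda_j^{10}})$, by \eqref{subg}, \eqref{major}, the decay of $\Phi$ and the Cauchy--Schwarz inequality. This is acceptable because $\ba_j$ is typical.

Apply Lemma \ref{twist} to $P=\prod_{j\le J}\psi_j^+$, and use \eqref{labels}, \eqref{Ly} and \eqref{block}. Since $\log x/\log y\asymp\lambda^{1/\gamma}$, we obtain, for $|\tau|\le1$,
\begin{equation}\label{cond}
\ex\Big[\mathbf 1_{d\in\mc T}\Big|\frac{L}{L_y}(\hf+i\tau,\chi_d)\Big|^2\ \Big|\ \ba_1,\dots,\ba_J\Big]\le\exp\big(C\lambda^5|1+i\tau e^J|^{3/4}\big).
\end{equation}
For $|\tau|>1$ the same bound follows from \eqref{crude} and \eqref{Ly}. Indeed, discarding the conditioning and the factor $e^{-2\Sigma}$ costs $\exp(O(e^{9\gamma T}))$, and $e^{9\gamma T}\le e^{3J/4}$.

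For a large constant $C'$, consider
\[
E_J(w)=\Big(\frac{L}{L_y}(\hf+we^{-J},\chi_d)-1\Big)\exp\big(w-C'\lambda^5(1+w)^{3/4}\big).
\]
The Dirichlet series of $L/L_y-1$ is supported on integers exceeding $y$. Also $\re(1+w)^{3/4}\ge|1+w|^{3/4}/3$ for $\re w\ge0$. Hence $E_J$ lies in the Hardy space $H^2$ of the right half-plane. By \eqref{cond}, $\mathbf 1_{d\in\mc T}\|E_J\|_{H^2}^2$ has conditional mean $O(1)$. Define
\[
\mc E_J=(\mc G_{J-1}\setminus\mc G_J)\cup\big(\mc G_J\cap\{\|E_J\|_{H^2}^2>e^{\lambda_J}\}\big),
\]
omitting the second set when $J<3n_0/4$. The required probability bound follows from \eqref{G} and Markov's inequality.

\emph{Step 5: conclusion.} Suppose that none of $\mc E_1,\dots,\mc E_J$ occurs. Then $\mc G_J$ holds. Since $|E_J(w)|^2\ll\|E_J\|_{H^2}^2/\re w$, we get
\begin{equation}\label{ratio}
\Big|\frac L{L_y}(\hf+z,\chi_d)-1\Big|\le(\re w)^{-1/2}\exp\big(C\lambda^5|1+w|^{3/4}-\re w\big)\qquad(\re w>0).
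\end{equation}
Let $z=e^{-t}$ with $|t-i+\hf|\le6/5$ and $1\le i\le n_0-2m$. Then $|\arg w|\le6/5$ and $|w|\ge e^{m-1}\gg\lambda^{1000}$, so the right side of \eqref{ratio} is at most $1/\lambda$. With \eqref{close} this gives $\log L(\hf+z,\chi_d)=\log L_y(\hf+z,\X)+O(1/\lambda)$. Cauchy's estimate in $t$ yields \eqref{approx}.

Finally let $i=n_0-2m$. By \eqref{Ly}, \eqref{ratio} and the functional equation,
\[
|L(\hf+z,\chi_d)|\le(1+|\re w|^{-1/2})\exp(\Sigma+Ce^{2m})\qquad(|z|\le3e^{1-i}).
\]
The singular factor is integrable. The area mean value inequality and Cauchy's estimate therefore give $|L'(\hf+z,\chi_d)|\le\exp(i+\Sigma+Ce^{2m})$ for $|z|\le2e^{1-i}$. At the point $t\in\mc C_i'$ where $|F_d|$ is largest we have $|z|\le e^{1-i}$ and
\[
|L'(\hf+z,\chi_d)|=\frac{|F_d(t)L(\hf+z,\chi_d)|}{2|z|}\ge\exp\big(i+\Sigma-Ce^m-H_i(F_d)\big).
\]
Jensen's bound gives \eqref{centre}.
\end{proof}

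\section{The exceptional sets: Proof of Theorems \ref{T2} and \ref{T3}}\label{S6}

We work on the space of Proposition \ref{couple} and treat two cases together. In the \emph{full case}, $n=n_0$ and $R=R_d(\hf,1)$. In the \emph{truncated case}, $n=\lceil\beta T\rceil$ and $R=R_d(\hf+(\log x)^{-\beta},1)$. Write $N=N(n)$. We fix $\theta$, and allow constants to depend on $\theta$ and $\beta$. Both theorems will follow from the next comparison.

\begin{pro}\label{compare}
Let $A>0$ and $1\le V\le n$. In both cases $[R\le N-V]\ll_Ae^{-AV}$. Also $[R\ge N+V]$ is $\ll_Ae^{-AV}$ in the truncated case, and $\ll_AV^{-A}$ in the full case.
\end{pro}

\subsection{Zeros away from the ends}
For $j\ge1$ let $Y_j'$ be $1$ plus the largest absolute value of a partial sum of $\X(p)/\sqrt p$ over $\mc P_j$. Put $Y_j'=0$ for $j\le0$. Then $Y_j'$ has Gaussian tails, and $\sup_{\mc C_i}|X_j|\ll Y_j'e^{-|i-j|}$.

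For a large integer $m\le n_0/10$ put $j_0=\lceil9\log m\rceil$. Let $\mc B_m$ be the union of the events
\[
\mc E_j\ \ (j\le n_0-m),\qquad\mc E_j'\ \ (j>j_0),\qquad Y_j+Y_j'>\max\big(m,\min(|j|,|n-j|)\big)\ \ (j\in\mathbb Z).
\]
Apply Lemma \ref{ends}(i) to each of them. For the index of the $\sigma$-field take $n_0-j+1$, $j$ and $1+\max(m,\min(|j|,|n-j|))$ respectively. Summing, we find that
\begin{equation}\label{Bm}
\pr(\mc B_m)+[\mc B_m]\ll e^{-cm^2}.
\end{equation}

Put $F^*=\sum_{1\le j\le j_0}X_j+\sum_{j>j_0}\overline G_j$. Let $1\le i\le\min(n,n_0-2m)$. Use \eqref{approx} with $m$ replaced by $\lfloor\min((n_0-i)/2,n_0/4)\rfloor$, together with Proposition \ref{couple}(i) and \eqref{decay}. Outside $\mc B_m$ this gives
\begin{equation}\label{star}
\sup_{\mc C_i}|F_d-F^*|\ll e^{-\gamma(n_0-i)/5}+e^{-m^3/2-i},\qquad\sup_{\mc C_i}|F^*-F|\ll m^{10}e^{-i}.
\end{equation}
Write $\partial(i)=\min(i,n_0-i)$. Since $3\kappa<\gamma/5$, it follows that
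\begin{equation}\label{FdF}
\sup_{\mc C_i}|F_d-F|\le e^{-3\kappa\partial(i)}\qquad(i\le n,\ \partial(i)\ge2m).
\end{equation}

For $\ell\ge3m$ let $\mc S_\ell$ be the set of $i\in[1,n]$ with $i\le\ell$ or $i>n-\ell$. Suppose that $[0,\ell]$ and $[n-\ell,n]$ contain cuts, and let $\ell<i\le n-\ell$. The interval $\mc I_j$ of Lemma \ref{local} then lies in $[1,n]$. Hence $r_j\le2\partial(i)$ and $\Delta_i(F)\ge\frac14e^{-2\kappa\partial(i)}$. By \eqref{FdF} and \eqref{stabN}, outside $\mc B_m$ we have
\begin{equation}\label{equal}
N_i(F_d)=N_i(F)\qquad(i\in[1,n]\setminus\mc S_\ell).
\end{equation}
If $\ell\ge n/2$ this statement is empty, and no cuts are needed.

\subsection{Zeros governed by the small primes}

\begin{lem}\label{left}
Let $A,\ep>0$, let $V\le n$ be large, and put $m=\lfloor V^{3/4}\rfloor$. Outside an event with $[\,\cdot\,]\ll_{A,\ep}e^{-AV}$, we have $R_d(\hf+e^{-2m},1)\le\ep V$.
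\end{lem}

\begin{proof}
By \eqref{Bm} we may discard $\mc B_m$. For $i\le2m$, \eqref{star} then gives $|F_d-F^*|\le e^{-cV}$ and $F^*\ll m^{10}$ on $\mc C_i$. In view of \eqref{stabH} and Lemma \ref{ends}(i), it is enough to prove that for all $A,\ep>0$,
\[
\pr\Big(\sum_{i=1}^{2m}h_i(F^*)>\ep V\ \Big|\ \mc F_V\Big)\ll e^{-AV}.
\]

For $2j_0\le i\le2m$, condition on all $\mc A_j$ with $j\le j_0$ or $j>V$. Then $F^*$ is Gaussian. The covariance matrix of its first $r$ derivatives at the points $i-\hf$ differs from that of $F$ by a positive semidefinite matrix of trace $o(1)$, as $V\to\infty$. So \eqref{small} holds for $F^*$. Thus $\exp(A'\sum_ih_i(F^*))$, with the sum over this range, has conditional mean at most $C_{A'}^{m}$ for every $A'$. This settles these $i$.

Now let $i<2j_0$, and put $h=V^{9/10}$. It suffices to show that $h_i(F^*)\ge h$ has conditional probability $\ll\exp(-ch^{4/3})$. Put $k=\lfloor h^{2/3}\rfloor$ and $u_0=h/10$. For $1\le l\le k$, the pigeonhole principle provides $u_l\in[u_0+2l,u_0+2l+1]$ and a set of $\lceil e^k\rceil$ primes with $|\log p-u_l|\le e^{-u_0/3}$. All these primes lie in sets $\mc P_j$ with $j\le j_0$. Let $\xi_l$ be the sum of $\X(p)$ over the $l$th set. Condition on the other $\X(p)$, and on the $\mc A_j$ with $j>j_0$.

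Suppose that two choices of the remaining variables, with sums $\xi_l$ and $\xi_l'$, both give $h_i(F^*)\ge h$. Subtract the two functions and multiply by $e^{su_0}/(2z)$, where $z=e^{-t}$ and $s=\hf+z$. With $z_0=e^{1/2-i}$ we get
\[
\sum_{l\le k}(\xi_l-\xi_l')u_le^{-s(u_l-u_0)}\ll e^{i-h+3u_0/2}+ku_0e^{k-u_0/3}\ll e^{-u_0/4}\qquad(|z-z_0|\le z_0/4).
\]
Apply the operator $\prod_{l'\ne l}(d/ds+u_{l'}-u_0)$ at $z_0$. It kills every term but the $l$th. Since $i\ll\log h$, Cauchy's estimate gives $|\xi_l-\xi_l'|\le(Cke^i)^ke^{-u_0/4}<1$. So the event determines all the integers $\xi_l$. They are independent, and each takes a given value with probability $O(e^{-k/2})$. The probability is therefore $\ll e^{-ck^2}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
We may assume that $V$ is large. We shall choose $m$ and $\ell$ with $3m\le\ell\le m^{3/2}$. Let $\tilde F$ be obtained from $F$ by replacing the $\omega_j$ with $2\ell<j\le n-2\ell$ by independent copies. It has the law of $F$, and is independent of $\mc F_{2\ell}$. We discard the following events:
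\begin{itemize}
\item the event $\mc B_m$, and the event that one of the copies has maximum above $\min(j,n-j)$;
\item the event that the cuts needed for \eqref{equal} are missing;
\item the event that $H_i(\tilde F)>\kappa m$ for some $i\in\mc S_\ell$.
\end{itemize}
By \eqref{Bm} and Lemmas \ref{gauss}(i) and \ref{ends}, their union has $[\,\cdot\,]\ll e^{-\eta\ell}$. On the complement, $\sup_{\mc C_i}|F-\tilde F|\ll\ell e^{-\ell}$ for $i\in\mc S_\ell$. So \eqref{stabH}, \eqref{stabN} and \eqref{FdF} give, for $i\in\mc S_\ell$,
\begin{equation}\label{three}
\begin{aligned}
H_i(F)&\ll H_i(\tilde F),\\
H_i(F_d)&\ll H_i(\tilde F)&&\text{if }\partial(i)\ge2m,\\
N_i(F_d)&=N_i(F)&&\text{if }\partial(i)\ge2m\text{ and }\Delta_i(\tilde F)>e^{-\kappa m}.
\end{aligned}
\end{equation}

First take $m=\lfloor V^{3/4}\rfloor$ and $\ell=\lceil A'V\rceil$, with $A'$ large in terms of $A$. Let $Z$ be the sum of $H_i(\tilde F)$ over those $i\in\mc S_\ell$ with $\partial(i)<2m$, or $i=n$, or $\Delta_i(\tilde F)\le e^{-\kappa m}$. Lemmas \ref{stable} and \ref{ends}(i) give $[Z>\ep V]\ll e^{-AV}$ for every fixed $\ep>0$. By \eqref{equal} and \eqref{three}, $N-R\le CZ$. This proves the first assertion. In the truncated case $\partial(i)\ge2m$ for all $2m\le i\le n$. So $R-N\le CZ+R_d(\hf+e^{-2m},1)$, and Lemma \ref{left} gives the second assertion.

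In the full case take $m=\lfloor\frac13\log V\rfloor$ and $\ell=\lceil A'm\rceil$. By \eqref{equal}, \eqref{three} and \eqref{centre},
\[
R-N\le C(\ell m+e^{2m})+R_d(\hf+e^{-2m},1).
\]
The first term is $o(V)$. The second is at most $V/2$ outside the event of Lemma \ref{left}. Since $e^{-\eta\ell}\ll V^{-A}$, the proof is complete.
\end{proof}

By Lemma \ref{gauss}(ii), $\pr(N>C_An)\le e^{-An}$. With $\theta=0$, every event therefore satisfies $\pr(\mc B)\ll_A\sqrt n\,[\mc B]+e^{-An}$. So for $V=n$ the three bounds of Proposition \ref{compare} also hold for the probabilities themselves.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\varphi'(\theta)=\alpha$. In each part the threshold may be rounded to an integer $k=\alpha n+O(1)$. Then $\Theta(k)\asymp n^{-1/2}e^{-nI(\alpha)}$, which has the order of the right side in the theorem.

In (a) we have $\theta<0$. By \eqref{llt} and Proposition \ref{compare},
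\[
\pr(R\le k)\le\sum_{k'\le k}\pr(N=k')+\sum_{V=1}^n[R\le N-V]\,\Theta(k+V)+\pr(R\le N-n)\ll\Theta(k).
\]
For the lower bound let $V$ be a large constant, and put $k_1=k-V-C_\theta$. The event $k_1\le N\le k_1+C_\theta$ has probability at least $c\,\Theta(k_1)$, where $c$ does not depend on $V$. Its intersection with $\{R\ge N+V\}$ has probability $O(\Theta(k_1)/V)$. On the rest of the event $R\le k$. Hence $\pr(R\le k)\gg\Theta(k)$.

In (b) and (c) we have $\theta>0$. The lower bounds follow in the same way, from the event $k+V\le N\le k+V+C_\theta$ and the bound for $[R\le N-V]$. In the truncated case we also have
\[
\pr(R\ge k)\le\sum_{k'\ge k}\pr(N=k')+\sum_{V=1}^n[R\ge N+V]\,\Theta(k-V)+\pr(R\ge N+n)\ll\Theta(k).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take $\theta=0$ in the full case. For every integer $k$,
\[
|\pr(R\le k)-\pr(N\le k)|\le\frac2{\sqrt n}\sum_{V=1}^n\big[\,|R-N|\ge V\big]+\pr(|R-N|\ge n)\ll\frac1{\sqrt n}.
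\]
The upper bound now follows from the normal approximation preceding \eqref{llt}. The lower bound holds because $R$ is an integer.
\end{proof}

\section{Real zeros near the central point: Proof of Theorem \ref{T1}}\label{S7}

In this section $D$ is a large integer with $K_1:=D^{3/2}\log D\le\sqrt{\log x}$. Let $i_1$ be the largest integer with $e^{-i_1}\log x\ge K_1$.

\begin{lem}\label{one}
Let $1\le i\le i_1$. Outside a proportion $O(e^{-cD})$ of $\mc D(x)$, we have $L(\hf+e^{-t},\chi_d)\ne0$ on $\mc C_i$ and
\begin{equation}\label{Hi}
H_i(F_d)\ll D\log D+K_1e^{i-i_1}.
\end{equation}
Outside a set of the same size, $R_d(\hf,\hf+e^{1-i_1})\ll K_1$.
\end{lem}

\begin{proof}
Write $f(z)=-\frac{L'}L(\hf+z,\chi_d)$ and $z_0=e^{1/2-i}$, and put
\[
\sigma=\max\Big(\frac{z_0}D,\ \frac{10^4D\log D}{\log x}\Big),\qquad K_0=\sigma\log x,\qquad y=K_0^{40/\sigma}.
\]
Then $\sigma\sqrt D\ll z_0\le D\sigma\le1$ and $y^D\le x^{1/100}$. Let $\Omega$ be the half-disc $\re z\ge\sigma/2$, $|z-\sigma/2|\le D^4\sigma$. It contains $e^{-t}$ for all $t\in\mc C_i$.

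\emph{Step 1: a Dirichlet polynomial.} Sum Lemma \ref{density} over strips of width $1/\log x$. Outside a proportion $O(e^{-cK_0})$, every non-trivial zero $\hf+\rho$ with $|\re\rho|>\sigma/4$ satisfies
\begin{equation}\label{far}
|\im\rho|\ge x^{c_1|\re\rho|/2}/\log x\ge K_0^{11}y^{3|\re\rho|}|\re\rho|.
\end{equation}
Assume this, and let $z\in\Omega$. In the Hadamard formula for $\re f(z)$, pair each such $\rho$ with $-\bar\rho$. The pair contributes $\gg\re z/|z-\rho|^2$ to $\sum\re(z-\rho)^{-1}$, and so does each remaining zero. Hence
\begin{equation}\label{had}
\sum_\rho\frac{\re z}{|z-\rho|^2}\ll\log x+|f(z)|.
\end{equation}
Selberg's explicit formula \cite[Lemma 2.4]{Ho} states that
\[
f(z)=P(z)+O\bigg(\frac1{\log^2y}\sum_\rho\frac{|y^{\rho-z}(1-y^{\rho-z})^2|}{|z-\rho|^3}\bigg),\qquad P(z)=\sum_{l\le y^3}\frac{\Lambda(l)w_y(l)\chi_d(l)}{l^{1/2+z}}.
\]
Here the trivial zeros are included, $0\le w_y\le1$, and $w_y(l)=1$ for $l\le y$. By \eqref{far} and $y^{-\sigma/4}=K_0^{-10}$, each zero contributes $O(K_0^{-10}\sigma/|z-\rho|^2)$. With \eqref{had} this gives
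\begin{equation}\label{selb}
\sigma f(z)=\sigma P(z)+O\big(K_0^{-9}(1+\sigma|P(z)|)\big)\qquad(z\in\Omega).
\end{equation}
In the model, $\|\sigma P(z)\|_{2D}\ll\sqrt D$ for $\re z\ge\sigma/4$. By \eqref{orth} and the area mean value inequality, $\ex_x\sup_\Omega|\sigma P|^{2D}\ll D^8(CD)^D$. So outside a further proportion $O(e^{-D})$,
\begin{equation}\label{up}
\sigma f(z)\ll D\qquad(z\in\Omega).
\end{equation}

\emph{Step 2: $f$ is not small at every test point.} Put $z_k=\sigma(1+k\sqrt{-1})$ for $1\le k\le D$, and $Q=\sum_k|\sigma P(z_k)|^2$. In the model $\ex Q\asymp D$. The vector $(\sigma P(z_k))_k$ is a linear function of the independent bounded pairs $(\X(p),\X(p)^2)$. We claim that this linear map has norm $O(1)$. The proper prime powers contribute a map of Hilbert--Schmidt norm $O(\sigma\sqrt D)$. For the primes we may drop the weights $w_y$, and the Gram matrix then has entries
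\[
\sigma^2\sum_{p>2}\frac{\log^2p}{p^{1+z_k+\bar z_l}}\ll\frac1{1+(k-l)^2}+\sigma^2.
\]
Schur's test proves the claim.

By Talagrand's inequality \cite{Ta}, a convex $O(1)$-Lipschitz function of independent bounded vectors has Gaussian tails about its median. Applied to $\sqrt Q$, this gives $\|Q-\ex Q\|_r\ll\sqrt{rD}$ for $2\le r\le D$. Take $r$ even and close to $cD$, and transfer this moment to the family by \eqref{orth}. Then $Q\gg D$ outside a proportion $O(e^{-cD})$. By \eqref{selb} we may assume that $|\sigma f(z_k)|\gg1$ for some $1\le k\le D$.

\emph{Step 3: propagation of smallness.} Let $b(z)=(z-z_0)/(z+z_0-\sigma)$. On the boundary of $\Omega$ we have $|b|\ge1-O(D^{-3})$. The disc $|b|\le1/10$ lies in the image of $\mc C_i'$. Suppose that $|\sigma f|\le10^{-h}$ on this disc, for an integer $1\le h\le D^2$. Apply the maximum principle to $\sigma f/b^h$ on the rest of $\Omega$. By \eqref{up},
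\[
1\ll|\sigma f(z_k)|\ll D|b(z_k)|^h\le D\exp\Big(-\frac{chz_0}{D^2\sigma}\Big),
\]
because $1-|b(z_k)|^2=\sigma(2z_0-\sigma)/(z_0^2+k^2\sigma^2)$. Thus
\[
h\ll D^2(\sigma/z_0)\log D\ll D\log D+K_1e^{i-i_1}.
\]
This is $o(D^2)$, so the restriction on $h$ is harmless. Since $F_d=2zf$, this bound and \eqref{up} prove \eqref{Hi}.

\emph{Step 4: the central disc.} Let $i=i_1$, so that $z_0\log x\asymp K_1$. By \eqref{up}, $f\ll\log x$ on $\Omega$. The function $\xi_d(\hf+z)$ is even and entire of order $1$. For $|z|\le10z_0$, \eqref{had} gives
\[
\Big|\frac{\xi_d(\hf+z)}{\xi_d(\hf+z_0)}\Big|=\prod_{\{\rho,-\rho\}}\Big|1+\frac{z^2-z_0^2}{z_0^2-\rho^2}\Big|\le\exp\Big(C\sum_\rho\frac{z_0^2}{|z_0-\rho|^2}\Big)\le e^{CK_1}.
\]
Put $M=|L(\hf+z_0,\chi_d)|/z_0$. Then $|L'(\hf+z,\chi_d)|\le e^{CK_1}M$ for $|z|\le2e^{1-i}$. On the image of $\mc C_i'$, integrating $f$ gives $|L|\ge e^{-CK_1}z_0M$. By \eqref{Hi}, $|L'|\ge e^{-CK_1}M$ at some point of that image, where $|z|\le e^{1-i}$. Jensen's bound finishes the proof.
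\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We use the notation of Section \ref{S6} in the full case, with $\theta=0$. We claim that
\begin{equation}\label{strong}
\pr(|R-N|>CD^{3/2}\log D)\ll e^{-cD}.
\end{equation}
Put $m=\lceil\sqrt D\rceil$. By Lemma \ref{one}, any fixed collection of $O(m)$ intervals $(i-1,i]$, together with the range $t>i_1$ and the central point, contributes $O(mD\log D+K_1)=O(K_1)$ to $R$. This holds outside probability $O(e^{-cD})$.

If $m>n_0/10$, this accounts for all of $R$. Also $N\ll D$ outside probability $e^{-D}$, by Lemma \ref{gauss}(ii). So \eqref{strong} holds in this case.

Otherwise take $\ell=D$. By \eqref{Bm} and Lemmas \ref{gap} and \ref{gauss}, outside probability $O(e^{-cD})$ we have \eqref{FdF}, \eqref{equal},
\[
\max_{i\in\mc S_\ell}H_i(F)\le\kappa m\qquad\text{and}\qquad\sum_{i\in\mc S_\ell}H_i(F)\ll D.
\]
The indices in $\mc S_\ell$ then contribute $O(D)$ to $N$. By \eqref{stabH}, those with $\partial(i)\ge2m$ contribute $O(D)$ to $R$. Only $O(m)$ indices remain, and \eqref{strong} follows.

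We may assume that $V$ is large. Choose $D\asymp(V/\log V)^{2/3}$ with a small implied constant, so that $CK_1\le V/3$. By Proposition \ref{quasi}, $\ex e^{\theta(N-\mu n)}\ll e^{C\theta^2n}$ for small real $\theta$. Hence
\[
\pr(|N-\mu n|\ge V/3)\ll\exp\big(-c\min(V^2/T,V)\big).
\]
Together with \eqref{strong} this proves the theorem.
\end{proof}

\end{document}
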